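\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathrm{E}}
\newcommand{\p}{\mathrm{P}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}

\begin{document}

\title{Quenched central limit theorem for a random walk on percolation clusters of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
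\maketitle

\begin{abstract}
We prove a quenched functional central limit theorem for the distance travelled by a random walk on an infinite Bernoulli percolation cluster, for every supercritical parameter and every Cayley graph of an acylindrically hyperbolic group. The open edges may carry i.i.d.\ elliptic conductances, and the theorem also holds for the displacement in any non-elementary action on a hyperbolic space. In place of regeneration times, the proof uses a mixing theorem valid on all nonamenable Cayley graphs: uniformly over bounded observables, the environment seen from the walker relaxes at rate $\exp(-cn^{1/3})$, and the exponent $1/3$ is optimal. If the closed edges are given a small conductance $\varepsilon$, the limiting variance is at least of order $1/\varepsilon$.
\end{abstract}

{\bf Keywords:} Quenched invariance principle, random conductance model, percolation, hyperbolic groups, indistinguishability

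\smallskip

{\bf MSC 2020:} 60K37, 60F17, 60K35, 20F67

\section{Introduction}

The fluctuations of random walk on a supercritical percolation cluster are well understood in two geometries. On $\mathbb Z^d$, a quenched invariance principle was proven in \cite{SS04,BB07,MP07}. On Galton-Watson trees, Piau \cite{Pia98} proved a functional central limit theorem for the distance to the root. For trees with i.i.d.\ conductances, the law of large numbers is due to \cite{GMPV12}, and Glatzel and Nagel \cite{GN24} obtained an annealed functional central limit theorem when the conductance law is uniformly elliptic and has an atom. They also asked how the variance behaves when a fraction of the edges has a conductance $\varepsilon$ tending to zero. These central limit theorems rest on regeneration times, at which the walk enters a new subtree and never leaves it.

Trees are the simplest nonamenable graphs. On a general nonamenable Cayley graph, Benjamini, Lyons and Schramm \cite{BLS99} showed that the walk on an infinite cluster has positive speed. Hermon and Hutchcroft \cite{HH21} proved that the clusters have anchored expansion and determined the decay of return probabilities. On hyperbolic groups, Sakamoto \cite{Sak24,Sak26} studied the dimension of the harmonic measure and proved that the speed is continuous in the percolation parameter. We are not aware of a central limit theorem for the walk on the cluster of any one-ended nonamenable Cayley graph, not even in the hyperbolic plane. Without disorder, such theorems were obtained for surface groups by renewal theory \cite{HMM18}, for hyperbolic groups in \cite{BQ16}, for acylindrically hyperbolic groups by Mathieu and Sisto \cite{MS20}, and for general actions on hyperbolic spaces in \cite{Cho23}. All of these proofs use the independence of the increments.

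We prove the quenched functional central limit theorem for all these groups and actions, throughout the supercritical phase. The main step needs only nonamenability. We show that the environment seen from the walker is a strongly mixing Markov chain, and we find the optimal rate. Ergodicity of this chain amounts to the indistinguishability of infinite clusters, proven by Lyons and Schramm \cite{LS99}. A stronger qualitative property follows from the work of Chifan and Ioana \cite{CI10}, see \cite{Mar15}, and quantitative versions of another kind are studied in \cite{CMP25}. These results do not provide a rate of mixing. We derive the rate from a Poincar\'e inequality on the space of environments, proven by sprinkling.

Section 2 contains the model and three theorems: the central limit theorem, the mixing rate, and the divergence of the variance as $\varepsilon\to0$. The estimates that replace the regeneration structure are stated in Section 3. They are proven in Section 4, together with the mixing rate. Sections 5 and 6 give the proofs of the other two theorems.

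\section{Model and Results}

Let $\Gamma$ be a nonamenable group with identity $o$ and a finite symmetric generating set $S\not\ni o$. Its Cayley graph $G$ has edges $\{x,xs\}$, degree $\Delta=|S|$, graph distance $d_G$ and critical probability $p_c$ for bond percolation. An environment $\omega$ assigns a conductance to each edge. Under $\p$, the conductances are i.i.d.\ with law
\begin{align}\label{law}
\mu=(1-p)\delta_0+p\mu_1,\qquad p_c<p\le1,\qquad \mu_1([\kappa^{-1},\kappa])=1,
\end{align}
for some $\kappa\ge1$. Edges with positive conductance are called open, and $I$ is the event that the open cluster of $o$ is infinite. Under the quenched law $P^x_\omega$, the walk $(X_n)$ starts at $x$ and jumps from $y$ to a neighbor $z$ with probability proportional to $\omega(y,z)$. We write $P_\omega=P_\omega^o$. The choice $\mu_1=\delta_1$ gives simple random walk on a percolation cluster.

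Translations act by $(x^{-1}\omega)(y,z)=\omega(xy,xz)$. The environment seen from the walker, $\omega_n=X_n^{-1}\omega$, is a Markov chain on $I$ with transition operator $\cP f(\omega)=E_\omega[f(\omega_1)]$. It is reversible for the probability measure
\[
\Q(\mathrm d\omega)\ \propto\ \one_I\sum_{s\in S}\omega(o,s)\,\p(\mathrm d\omega),
\]
whose density is bounded above and below on $I$.

An isometric action of $\Gamma$ on a separable geodesic Gromov hyperbolic space $\cH$ is \emph{non-elementary} if there are two loxodromic elements without a common fixed point in $\partial\cH$. We fix a base point $\mathbf b\in\cH$ and write $d_\cH(x,y)$ for the distance between $x\mathbf b$ and $y\mathbf b$. The action is \emph{acylindrical} if for each $r$ there is $R(r)$ such that the number of group elements that move each of two points at distance at least $R(r)$ by at most $r$ is uniformly bounded. A group with a non-elementary acylindrical action is \emph{acylindrically hyperbolic} \cite{Osi16}. Examples are non-elementary hyperbolic and relatively hyperbolic groups, most mapping class groups, and $\mathrm{Out}(F_n)$ for $n\ge2$. We measure the displacement of the walk in one of two ways:
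\begin{itemize}
\item[(A)] $d=d_G$, where $\Gamma$ is acylindrically hyperbolic;
\item[(B)] $d=d_\cH$, for an arbitrary non-elementary action of $\Gamma$.
\end{itemize}
By the subadditive ergodic theorem, $d(o,X_n)/n$ converges almost surely on $I$ to a constant $v$. Set
\[
W^n_t=\frac1{\sqrt n}\big(d(o,X_{\lfloor tn\rfloor})-\lfloor tn\rfloor v\big),\qquad t\in[0,1].
\]

\begin{thm}\label{thm:CLT}
In both settings (A) and (B), we have $v>0$, and there is a constant $\sigma^2\in(0,\infty)$ such that for $\p$-almost every $\omega\in I$,
\[
(W^n_t)_{t\in[0,1]}\xrightarrow[n\to\infty]{d}(\sigma B_t)_{t\in[0,1]}
\]
under $P_\omega$ in the Skorokhod topology, where $B$ is a standard Brownian motion.
\end{thm}

The annealed statement follows by integration. The next theorem is the main tool, and it involves no hyperbolicity.

\begin{thm}\label{thm:mixing}
Let $G$ be any nonamenable Cayley graph and let $\mu$ be as in \eqref{law}. There are $c,C>0$ such that for all $n\ge1$,
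\[
\sup_{\|f\|_\infty\le1}\var_\Q(\cP^nf)\le C\e^{-cn^{1/3}}.
\]
If $p<1$, the supremum is at least $c\,\e^{-Cn^{1/3}}$.
\end{thm}

Finally, consider the conductance laws $\mu_\varepsilon=\alpha\delta_\varepsilon+(1-\alpha)\mu_1$ of \cite{GN24}. They are of the form \eqref{law} for every $\varepsilon>0$, and also for $\varepsilon=0$ if $1-\alpha>p_c$. Denote by $\sigma^2(\varepsilon)$ the corresponding variance in setting (A).

\begin{thm}\label{thm:volatility}
If $0<\alpha<1-p_c$, there is $c>0$ such that $\sigma^2(\varepsilon)\ge c/\varepsilon$ for all $\varepsilon\in(0,\kappa^{-1})$. In particular,
\[
\sigma^2(0)<\lim_{\varepsilon\to0}\sigma^2(\varepsilon)=\infty.
\]
\end{thm}

\begin{remark}
The $\Delta$-regular tree is covered by (A). The walk on it eventually stays among the descendants of one vertex, so $\sigma^2(\varepsilon)$ is the variance of \cite{GN24} for the constant offspring number $\Delta-1$, and $1-\alpha>p_c$ is their supercriticality condition. They prove $\liminf_{\varepsilon\to0}\sigma^2(\varepsilon)>0$ and expect, in \cite[Remark 2.3]{GN24}, that this limit is smaller than $\sigma^2(0)$. Theorem \ref{thm:volatility} shows that the opposite inequality holds. We do not prove a matching upper bound for $\sigma^2(\varepsilon)$, and we do not treat Galton-Watson trees with general offspring law.
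\end{remark}

\begin{remark}
The observable $f$ in Theorem \ref{thm:mixing} may depend on the whole environment, including the other clusters. Applying inequality \eqref{weakPI} below to an indicator shows that every event $A$ with $0<\Q(A)\le1/2$ satisfies
\[
\int_A P_\omega(\omega_1\notin A)\,\Q(\mathrm d\omega)\ge \frac{c\,\Q(A)}{\log^2(1/\Q(A))}.
\]
This is a quantitative form of indistinguishability, which only asserts that the left side is positive.
\end{remark}

\section{Mixing structure}

We replace independence between regeneration times by two estimates: a Poincar\'e inequality for the environment, and a bound on the failure of additivity of the distance along the path. Constants $c,C>0$ may depend on $G$, $\mu$ and the action, and may change from line to line.

We build the environment in two stages. For $q\in(p_c,p)$, let $\eta,\beta,\xi$ be independent i.i.d.\ fields on the edges, where $\eta(e)$ is Bernoulli with parameter $q$, $\beta(e)$ is Bernoulli with parameter $a=(p-q)/(1-q)$, and $\xi(e)$ has law $\mu_1$. If $p=1$, we take $q=a=1$ instead. Then
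\[
\omega=\xi\max(\eta,\beta)
\]
has law $\p$, and we also write $\p$ for the joint law. If $F$ is a function of these fields, $F_x$ is its value after translation by $x^{-1}$, so that $F_o=F$. We use the mass transport principle: $\sum_x\E[\Phi(o,x)]=\sum_x\E[\Phi(x,o)]$ for nonnegative random functions $\Phi$ whose law is invariant under the diagonal action.

\begin{lem}[Expanding subgraph]\label{lem:ocean}
One can choose $q$, a constant $\iota>0$ and an equivariant set $O=O(\eta)\subseteq\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] Every finite $B\subset O$ is joined to $O\setminus B$ by at least $\iota|B|$ edges that are open in $\eta$.
\item[(ii)] Let $D_x$ be the set of vertices joined to $x$ by an $\omega$-open path in $\Gamma\setminus O$, with $D_x=\emptyset$ for $x\in O$. Then $\Lambda=1+|D_o|$ satisfies $\p(\Lambda>n)\le C\e^{-cn}$.
\end{itemize}
\end{lem}

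We fix such a $q$ from now on. By (i), every vertex of $O$ lies in an infinite cluster of $\eta$. Cheeger's inequality gives, for $g\in\ell^2(O)$,
\begin{align}\label{cheeger}
\sum_{x\in O}g(x)^2\le\frac{2\Delta}{\iota^2}\sum_{\{x,y\}\subset O:\ \eta(x,y)=1}(g(x)-g(y))^2.
\end{align}
By (ii), every infinite cluster of $\omega$ meets $O$. Hence these clusters are transient, and $p_O=\p(o\in O)>0$.

Functions on $I$ are extended by zero outside $I$. For such a function, set
\[
\cE_\pm(f)=\sum_{s\in S}\E\big[\one_{\{\omega(o,s)>0\}}(f_o\mp f_s)^2\big].
\]
The form $\cE_-$ controls the spectrum of $\cP$ near $-1$.

\begin{proposition}[Weighted Poincar\'e inequality]\label{prop:PI}
For either sign and every bounded $f$ on $I$, with $\bar f=\E[f\,|\,o\in O]$,
\[
\E\big[\one_I\,\Lambda^{-2}(f-\bar f)^2\big]\le C\,\cE_\pm(f).
\]
\end{proposition}

Let $\bbQ$, with expectation $\bbE$, be the law under which $\omega$ has law $\Q$ and, given $\omega$, $(X_n)_{n\ge0}$ and $(X_{-n})_{n\ge0}$ are independent walks from $o$. By reversibility, $\bbQ$ is invariant under time reversal and under the shift
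\[
\theta(\omega,(X_n)_{n\in\mathbb Z})=(X_1^{-1}\omega,(X_1^{-1}X_{n+1})_{n\in\mathbb Z}).
\]
Theorem \ref{thm:mixing} implies that $\theta$ is mixing, so all its powers are ergodic. In the following lemmas, norms refer to $\bbQ$.

\begin{lem}[Additive functionals]\label{lem:additive}
Let $r\ge2$, let $Y\in L^{2r}$ be a function of $(\omega,X_0,\dots,X_N)$ and let $\Sigma_m=\sum_{j<m}(Y\circ\theta^{jN}-\bbE Y)$. Then
\[
\Big\|\max_{m\le n}|\Sigma_m|\Big\|_r\le C_r\sqrt n\,\|Y\|_{2r},
\]
with $C_r$ independent of $N$ and $Y$. Moreover, $\varsigma=\lim_n n^{-1/2}\|\Sigma_n\|_2$ exists and $(n^{-1/2}\Sigma_{\lfloor tn\rfloor})_t$ converges in distribution to $\varsigma B$.
\end{lem}

\begin{lem}[Positive speed]\label{lem:speed}
In both settings, $v>0$.
\end{lem}

\begin{lem}[Moment bounds on the defect]\label{lem:deviation}
In both settings, the defects
\[
\Psi_{m,n}=d(X_{-m},o)+d(o,X_n)-d(X_{-m},X_n)
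\]
satisfy $\sup_{m,n\ge0}\|\Psi_{m,n}\|_r<\infty$ for every $r<\infty$.
\end{lem}

\section{Proofs of auxiliary results}

\subsection{Proof of Lemma \ref{lem:ocean}}

For $p=1$, take $O=\Gamma$. For $p<1$, we combine Vir\'ag's construction of islands and oceans \cite{Vir00} with a change of measure in the spirit of Pete's appendix to \cite{CP04}. The input is the theorem of Hermon and Hutchcroft \cite[Theorem 1.1]{HH21}: on a nonamenable transitive graph with $p>p_c$, the cluster $\mathcal C$ of $o$ satisfies
\begin{align}\label{HH}
\p(n\le|\mathcal C|<\infty)\le\e^{-c_pn}\qquad\text{for some }c_p>0\text{ and all }n\ge1.
\end{align}

For a finite set $A$, let $\partial A$ be its edge boundary, $\partial_\eta A$ the set of $\eta$-open edges in $\partial A$, and $\Phi(A)=\iota|A|-|\partial_\eta A|$. Call $A$ an \emph{island} if $\Phi(B)\le\Phi(A)$ for all $B\subseteq A$. Let $O$ be the set of vertices that lie in no island.

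Since $\Phi(A\cup B)+\Phi(A\cap B)\ge\Phi(A)+\Phi(B)$, adding an island to a finite set cannot decrease $\Phi$. Hence finite unions of islands are islands. Also, $\Phi$ is additive on disjoint sets with no $\eta$-open edge between them, so the $\omega$-connected components of an island are islands.

Suppose that a finite $B\subset O$ violates (i). Choose an island $A$ containing all neighbors of $B$ outside $O$. Then $\Phi(A\cup B)>\Phi(A)$. A maximizer of $\Phi$ among the subsets of $A\cup B$ is an island and is not contained in $A$. So it meets $B\subset O$, which is impossible.

If $|D_o|\ge n\geq 1$, some $\omega$-connected set of $n$ vertices containing $o$ is covered by an island. The component $A$ of $o$ in that island is $\omega$-connected, has $|A|\ge n$, and satisfies $|\partial_\eta A|\le\iota|A|$, because $\Phi(A)\ge\Phi(\emptyset)$. For a fixed $A\ni o$ of size $m$, the first and the last condition concern disjoint sets of edges, and
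\[
\p(A\text{ is $\omega$-connected})=\p(\mathcal C=A)(1-p)^{-|\partial A|}.
\]
For $t\in(0,1)$, Markov's inequality gives $\p(|\partial_\eta A|\le\iota m)\le t^{-\iota m}(1-q+qt)^{|\partial A|}$. As $|\partial A|\le\Delta m$, we obtain
\[
\p(|D_o|\ge n)\le\sum_{m\ge n}\p(|\mathcal C|=m)\bigg[t^{-\iota}\Big(\frac{1-q+qt}{1-p}\Big)^{\Delta}\bigg]^m.
\]
Choose $q$ close to $p$ and $t$ small, and then $\iota$ small, so that the bracket is less than $\e^{c_p/2}$. Now (ii) follows from \eqref{HH}. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:PI}}

Let $F$ be a square integrable function of an i.i.d.\ field on the edges. Write $F=\sum_AF^A$ for its orthogonal (Hoeffding) decomposition, indexed by finite edge sets $A$, and let $V(A)$ be the set of endpoints of $A$. We distribute the variance of $F$ over the vertices by the seminorms
\[
N_z(F)=\bigg(\sum_{A:\ z\in V(A)}\frac{\E[(F^A)^2]}{|V(A)|}\bigg)^{1/2},\qquad z\in\Gamma.
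\]
They satisfy $\sum_zN_z(F)^2=\var F$, $N_z(F_x)=N_{x^{-1}z}(F)$ and, by the Cauchy-Schwarz inequality, $|\cov(F,F')|\le\sum_zN_z(F)N_z(F')$. Let $\Pi_k$ be the law of simple random walk on $G$ after $2k$ steps. By Kesten's theorem \cite{Kes59}, convolution with $\Pi_k$ has norm $\rho^{2k}$ on $\ell^2(\Gamma)$ for some $\rho<1$. This yields the known spectral gap of the Bernoulli shift (see \cite{LN11}):
\begin{align}\label{gap}
\sum_x\Pi_k(x)\,|\cov(F,F_x)|\le\rho^{2k}\var F.
\end{align}

\subsubsection{Removing the sprinkled edges}

We first show that
\begin{align}\label{step1}
\E\big[\one_{\{o\in O\}}\var(f\,|\,\eta)\big]\le C\,\cE_\pm(f).
\end{align}
This is a quantitative counterpart of the spectral gap argument in \cite{CI10}. Let $N^\eta_z$ be the above seminorms for the field $(\beta,\xi)$, with $\eta$ held fixed. By mass transport, the left side of \eqref{step1} equals
\[
\E\sum_z\one_{\{o\in O\}}N_z^\eta(f_o)^2=\E\sum_{x\in O}N_o^\eta(f_x)^2.
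\]
Thus $g(x)=N^\eta_o(f_x)$ is almost surely in $\ell^2(O)$, and $|g(x)-g(y)|\le N_o^\eta(f_x\mp f_y)$. Applying \eqref{cheeger} and transporting the mass back, we get the upper bound
\[
C\sum_{s\in S}\E\big[\one_{\{o,s\in O,\ \eta(o,s)=1\}}\var(f_o\mp f_s\,|\,\eta)\big]\le C\,\cE_\pm(f).
\]
For $p=1$, inequality \eqref{step1} is already the assertion. From now on, $p<1$.

\subsubsection{Comparing different clusters}

Set $F=\one_I(f-\bar f)$, $M=\E[F\,|\,\eta]$ and $h=\one_{\{o\in O\}}M$, so that $\E h=0$. We use hypercontractivity of the biased cube \cite[Chapter 10]{OD14}: for $p,\lambda\in(0,1)$ there is $r_0\in(1,2)$ such that $\sum_A\lambda^{|A|}\E[(H^A)^2]\le\|H\|_{r_0}^2$ for every function $H$ of i.i.d.\ Bernoulli variables with parameter $p$. Take
\[
\lambda=\frac{q(1-p)}{p(1-q)}<1,
\]
the squared correlation of $\eta(e)$ and $\one_{\{\omega(e)>0\}}$. Then the left side equals $\|\E[H|\eta]\|_2^2$ for functions $H$ of the set of $\omega$-open edges. Averaging over $\xi$ first, we obtain $\|\E[H|\eta]\|_2\le\|H\|_{r_0}$ for all functions $H$ of $\omega$. Fix $\gamma>1$ with $r=\gamma r_0<2$ and take $H=|F|^\gamma$. Jensen's inequality gives
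\begin{align}\label{hyper}
\|h\|_{2\gamma}\le\|M\|_{2\gamma}\le\|F\|_r.
\end{align}

Let $\psi=\sum_x\Pi_k(x)\one_{\{x\in O\}}$. It takes values in $[0,1]$, has mean $p_O$, and $\var\psi\le\rho^{4k}$ by \eqref{gap}. Since $\Pi_k$ is symmetric,
\[
\mathcal D:=\sum_x\Pi_k(x)\E\big[\one_{\{o,x\in O\}}(M_o-M_x)^2\big]=2\E[h^2\psi]-2\sum_x\Pi_k(x)\E[h_oh_x].
\]
By \eqref{gap}, H\"older's inequality and \eqref{hyper},
\begin{align}\label{step2}
p_O\E[h^2]\le\tfrac12\mathcal D+\rho^{2k}\E[h^2]+\|h\|_{2\gamma}^2\|\psi-p_O\|_{\gamma/(\gamma-1)}\le\tfrac12\mathcal D+\epsilon_k\|F\|_r^2,
\end{align}
where $\epsilon_k\to0$ does not depend on $f$.

To bound $\mathcal D$, fix $x$ with $\Pi_k(x)>0$ and a nearest neighbor path $o=x_0,\dots,x_{2k}=x$, possibly with repetitions. Let $J$ be the event that $\beta=1$ on all its edges. It is independent of $\eta$ and has probability at least $a^{2k}$. Because the length is even, for either sign we have, on $\{o,x\in O\}$,
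\[
|M_o-M_x|\le|M_o-F_o|+|M_x-F_x|+\sum_{i=1}^{2k}|f_{x_{i-1}}\mp f_{x_i}|.
\]
On $J$, all edges of the path are open. Squaring, integrating over $J\cap\{o,x\in O\}$ and using \eqref{step1} gives $\mathcal D\le C_k\cE_\pm(f)$. Together with \eqref{step1} and \eqref{step2}, this shows that
\begin{align}\label{onO}
V:=\E\big[\one_{\{o\in O\}}F^2\big]=\E\big[\one_{\{o\in O\}}\var(f|\eta)\big]+\E[h^2]\le C_k\cE_\pm(f)+C\epsilon_k\|F\|_r^2.
\end{align}

\subsubsection{Extension to the whole cluster}

Set
\[
b=\sum_{s\in S}\one_{\{\omega(o,s)>0\}}\big((F_o\mp F_s)^2+\one_{\{s\in O\}}F_s^2\big),
\]
so that $\E b\le\cE_\pm(F)+\Delta V$. On $I\cap\{o\notin O\}$, there is a simple open path from $o$ to $O$ whose vertices, except the last, lie in $D_o$. The Cauchy-Schwarz inequality along this path gives $F^2\le\Lambda\sum_{u\in D_o}b_u$. By mass transport,
\[
\E\big[\one_{\{o\notin O\}}\Lambda^{-2}F^2\big]\le\E\Big[\frac{\one_{\{o\notin O\}}}{|D_o|}\sum_{u\in D_o}b_u\Big]\le\E b.
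\]
We have $\cE_+(F)=\cE_+(f)$ and $\cE_-(F)\le2\cE_-(f)+8\Delta\bar f^2$. For some $s$, the event $\{o,s\in O,\ \eta(o,s)=1\}$ has positive probability, and on it $2\bar f=(f_o+f_s)-F_o-F_s$. Hence $\bar f^2\le C(\cE_-(f)+V)$. For either sign, we conclude from \eqref{onO} that
\[
\E[\Lambda^{-2}F^2]\le C(\cE_\pm(f)+V)\le C_k\cE_\pm(f)+C\epsilon_k\|F\|_r^2,
\]
where $C$ does not depend on $k$. Finally, $\|F\|_r^2\le\|\Lambda\|_{2r/(2-r)}^2\E[\Lambda^{-2}F^2]$, and $\Lambda$ has all moments. For $k$ large, the last term can therefore be absorbed in the left side. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:mixing}}

\subsubsection{Upper bound}

In $L^2(\Q)$, the form $\langle f,(1\mp\cP)f\rangle=\frac12\bbE[(f(\omega_0)\mp f(\omega_1))^2]$ is comparable to $\cE_\pm(f)$. Splitting according to whether $\Lambda\le L$, Proposition \ref{prop:PI} and Lemma \ref{lem:ocean} give, for all $L\ge1$,
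\begin{align}\label{weakPI}
\var_\Q f\le CL^2\langle f,(1\mp\cP)f\rangle+C\e^{-cL}\|f\|_\infty^2.
\end{align}
This is a weak Poincar\'e inequality in the sense of \cite{RW01}. Write $f=f_++f_-$ with $f_\pm=\frac12(1\pm\cP)f$. By the spectral theorem, $\langle f_\pm,(1\mp\cP)f_\pm\rangle\le\frac12\langle f,(1-\cP^2)f\rangle$. Applying \eqref{weakPI} to $f_+$ and $f_-$, we find
\[
\var_\Q f\le CL^2\big(\var_\Q f-\var_\Q(\cP f)\big)+C\e^{-cL}\|f\|_\infty^2.
\]
If $\|f\|_\infty\le1$, then $u_n=\var_\Q(\cP^nf)$ thus satisfies $u_n\le CL^2(u_n-u_{n+1})+C\e^{-cL}$. Iteration gives $u_n\le\e^{-n/(CL^2)}+C\e^{-cL}$, and we choose $L=n^{1/3}$.

\subsubsection{Lower bound}

Let $p<1$. A \emph{pipe} is a simple open path $z_0,\dots,z_L$ in an infinite cluster, where $z_0$ has degree 1 and $z_1,\dots,z_{L-1}$ have degree 2. Let $\pi_L$ be the probability that a pipe starts at $o$. Fix a simple path with $2L$ edges through $o$. With probability at least $\p(I)$, some neighbor of the path is connected to infinity without touching it. Now open the path and one edge to that neighbor, and close all other edges touching the path. Then a pipe starts at one of its two ends, so $\pi_L\ge\e^{-CL}$.

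Let $f=1-j/L$ if $o$ is the vertex $z_j$ of a pipe, and $f=0$ otherwise. This is well defined, since distinct pipes can share only their last vertex. By mass transport, $\E_\Q[f^2]\ge cL\pi_L$ and $\langle f,(1-\cP)f\rangle\le C\pi_L/L$. As $f$ vanishes when all $\Delta\ge3$ edges at $o$ are open, $\var_\Q f\ge c\,\E_\Q[f^2]$. Jensen's inequality for the spectral measure of $f-\E_\Q f$ yields, for large $L$,
\[
\var_\Q(\cP^nf)\ge(1-CL^{-2})^{2n}\var_\Q f\ge c\,\e^{-Cn/L^2-CL}.
\]
Take $L$ of order $n^{1/3}$. \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:additive}}

We use Gordin's martingale approximation \cite{Gor69}. The operator $\cP^n-\E_\Q$ has norm at most 2 on $L^1$, and by Theorem \ref{thm:mixing} it has norm at most $C_r\e^{-c_rn^{1/3}}$ from $L^\infty$ to $L^{2r}$. By the Riesz-Thorin theorem, its norms from $L^{2r}$ to $L^r$ are summable in $n$. Hence, with $\phi(\omega)=E_\omega Y-\bbE Y$, the function $u=\sum_{j\ge0}\cP^{jN}\phi$ satisfies $\|u\|_r\le C_r\|Y\|_{2r}$. The process $\Sigma_m+u(\omega_{mN})-u(\omega_0)$ is a martingale with stationary ergodic increments. Moreover, $\max_{m\le n}|u(\omega_{mN})|$ has $L^r$ norm at most $(n+1)^{1/r}\|u\|_r$ and is $o(\sqrt n)$ in probability. The claims follow from the inequalities of Burkholder and Doob and the martingale invariance principle \cite[Section 18]{Bil99}. \hfill$\Box$

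\subsection{Proof of Lemma \ref{lem:speed}}

In this subsection and the next, $d=d_\cH$ and $K=\max_{s\in S}d(o,s)$. Since $d\le Kd_G$, it suffices to treat setting (B). The Gromov product $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$ satisfies, for some $\delta\ge0$,
\begin{align}\label{hyp}
(y|z)_x\ge\min\{(y|w)_x,(w|z)_x\}-\delta.
\end{align}
As in Maher and Tiozzo's treatment of independent increments \cite{MT18}, we work with a stationary measure on horofunctions. The new difficulty is that each cluster could select its own bounded region or boundary point of $\cH$. We rule out both possibilities first.

\subsubsection{Clusters do not select bounded sets}

\begin{lem}\label{lem:bounded}
Let $A\subseteq I$ have positive probability, and call $x$ marked if $x^{-1}\omega\in A$. For every $R$, with positive probability some cluster contains marked vertices $x,y$ with $d(x,y)>R$.
\end{lem}

\begin{proof}
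Suppose not. The shift action is mixing and $d$ is unbounded, so there is $g$ with $d(o,g)>3R$ such that $o$ and $g$ are both marked with positive probability. We work on this event. Fix a path from $o$ to $g$, and obtain $\omega'$ from $\omega$ by giving its closed edges independent conductances with law $\mu_1$. The law of $\omega'$ is absolutely continuous with respect to $\p$.

Let $X$ be the walk in $\omega$ started at $o$. By transience it eventually avoids the path, and off the path it moves like the walk in $\omega'$. So the ergodic theorem applies to both sequences $X_n^{-1}\omega$ and $X_n^{-1}\omega'$: each visits a given event $A'$ with frequency $\Q(A')$. Choose $B$ depending on finitely many edges with $\Q(A\triangle B)<\Q(A)/2$. For all large $n$, we have $X_n^{-1}\omega\in B$ if and only if $X_n^{-1}\omega'\in B$. Hence the times at which both environments lie in $A$ have lower density at least $\Q(A)-2\Q(A\triangle B)>0$.

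Thus the $\omega$-cluster of $o$ contains a vertex $x$ marked in both $\omega$ and $\omega'$. In the same way, the $\omega$-cluster of $g$ contains such a vertex $y$. Our assumption for $\omega$ gives $d(o,x)\le R$ and $d(y,g)\le R$, and for $\omega'$ it gives $d(x,y)\le R$. This contradicts $d(o,g)>3R$.
\end{proof}

\subsubsection{Clusters do not select boundary measures}

\begin{lem}\label{lem:boundary}
There is no measurable family $(m_\omega)_{\omega\in I}$ of probability measures on $\partial\cH$ such that $m^x=x\,m_{x^{-1}\omega}$ is almost surely constant on each infinite cluster.
\end{lem}

\begin{proof}
Suppose there is one. For $x$ in an infinite cluster of $\eta$, set $\bar m^x=\E[m^x\,|\,\eta]$. This measure depends only on the $\eta$-cluster of $x$. Let $t(x)$ be the probability that three independent samples from $\bar m^x$ are distinct. Mark $x$ if, with probability greater than $t(x)/2$, they are distinct and their three Gromov products at $x$ are at most $R$. Two marked vertices of one $\eta$-cluster share such a triple. They are then both near the center of one ideal triangle, so their distance is at most $2R+C\delta$. By Lemma \ref{lem:bounded} applied to $\eta$, no vertex is marked, whatever the value of $R$. Hence $t(x)=0$, and $\bar m^x$ consists of one or two atoms.

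Any two infinite $\eta$-clusters are joined in $\omega$ with positive conditional probability given $\eta$. On that event they have the same measure $m^x$, so their sets of atoms intersect. A pairwise intersecting family of sets of size at most two either has a nonempty intersection, or its union has three points. We obtain a finite nonempty subset of $\partial\cH$ that depends equivariantly on $\eta$. The expectation of the uniform measure on it is a $\Gamma$-invariant probability measure on $\partial\cH$. But a probability measure invariant under a loxodromic element is carried by its two fixed points, and the action is non-elementary.
\end{proof}

\subsubsection{A harmonic family of measures}

Let $Z$ be the closure in $\mathbb R^\Gamma$ of the functions $d(z,\cdot)-d(z,o)$, $z\in\Gamma$. It is compact and metrizable, and $\Gamma$ acts continuously by $(gh)(x)=h(g^{-1}x)-h(g^{-1})$. For $h,h'\in Z$, set
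\[
(h|y)_x=\tfrac12\big(d(x,y)+h(x)-h(y)\big),\qquad(h|h')_x=\sup_{y\in\Gamma}\min\{(h|y)_x,(h'|y)_x\}.
\]
Then $(h|y)_x+(h|x)_y=d(x,y)$, and by continuity \eqref{hyp} remains true when one of $y,z,w$ is replaced by $h$. If $(h|h)_o=\infty$, all sequences $(y_n)$ with $(h|y_n)_o\to\infty$ converge to the same point $[h]\in\partial\cH$. The map $h\mapsto[h]$ is Borel and equivariant, and $(h|h')_o=\infty$ implies that $[h]$ and $[h']$ are defined and equal.

The measurable families $(\nu_\omega)_{\omega\in I}$ of probability measures on $Z$ form a weak-$*$ compact convex subset of the dual of $L^1(\Q;C(Z))$. By the Markov-Kakutani theorem, there is a family with
\[
\nu_\omega=\sum_{s\in S}P_\omega(X_1=s)\,s\,\nu_{s^{-1}\omega}.
\]
Then $\nu^x=x\,\nu_{x^{-1}\omega}$ is a harmonic function of $x$ on every infinite cluster.

Let $w(\omega)=\max_{\zeta\in\partial\cH}\nu_\omega\{h:[h]=\zeta\}$. We have $w\le\cP w$, so $w$ is constant by stationarity and ergodicity. If $w>0$, harmonicity implies that the finite set of points $\zeta$ with $\nu^x\{[h]=\zeta\}=w$ is the same at the two ends of an open edge. This contradicts Lemma \ref{lem:boundary}. Hence $w=0$, and $(h|h')_o<\infty$ for $\nu_\omega\otimes\nu_\omega$-almost all pairs.

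Call a vertex $x$ of an infinite cluster \emph{good} if $\nu^x\otimes\nu^x\{(h|h')_x>R\}\le1/9$, where $R$ is so large that $o$ is good with positive probability. For good $x$ and every $y$, the set $U=\{h:(h|y)_x>R\}$ has $\nu^x(U)\le1/3$. Put $R'=2R+\delta$ and let $z$ be good with $(z|y)_x>R'$. Any $h$ with $(h|x)_z\le R$ has $(h|z)_x\ge d(x,z)-R>R+\delta$, and so lies in $U$ by \eqref{hyp}. Thus $\nu^z(U)\ge2/3$. The maximal inequality for the martingale $\nu^{X_n}(U)$ now gives
\begin{align}\label{escape}
P^x_\omega\big((X_n|y)_x\le R'\text{ whenever $X_n$ is good}\big)\ge\tfrac12\qquad\text{for good $x$ and all $y$}.
\end{align}

\subsubsection{Linear progress}

Let $\ell=3R'+2\delta+1$. By Lemma \ref{lem:bounded}, \eqref{escape} and the Markov property, there is $N$ for which the following event has positive probability under $\bbQ$:
\begin{itemize}
\item $X_0$ and $X_N$ are good and $d(X_0,X_N)\ge\ell$;
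\item $(X_i|X_N)_{X_0}\le R'$ for all $i\le0$ with $X_i$ good;
\item $(X_i|X_0)_{X_N}\le R'$ for all $i\ge N$ with $X_i$ good.
\end{itemize}
Let $t_1<t_2<\dots$ be the positive multiples of $N$ at which the shifted event occurs. By the ergodic theorem, $t_j=O(j)$. Set $x_j=X_{t_j}$ and $y_j=X_{t_j+N}$. Then
\[
d(x_j,x_{j+1})\ge(x_{j+1}|y_j)_{x_j}=d(x_j,y_j)-(x_{j+1}|x_j)_{y_j}\ge\ell-R'>R'+\delta.
\]
Since $(x_1|y_j)_{x_j}\le R'$, inequality \eqref{hyp} forces $(x_1|x_{j+1})_{x_j}\le R'+\delta$. Therefore
\[
d(x_1,x_{j+1})\ge d(x_1,x_j)+\ell-R'-2(R'+\delta)=d(x_1,x_j)+1,
\]
and $v>0$. \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:deviation}}

\subsubsection{The distance in the hyperbolic space}

Define the bounded function
\[
g_N(\omega)=\inf_{z\in\Gamma}E_\omega[d(z,X_N)-d(z,o)]=E_\omega[d(o,X_N)]-2\sup_{z\in\Gamma}E_\omega[(z|X_N)_o].
\]
Since $\bbE[d(o,X_N)]=vN+o(N)$, stationarity gives $\bbE[(X_{-N}|X_N)_o]=o(N)$. Given $\omega$, the points $X_{-N}$ and $X_N$ are i.i.d., so by \eqref{hyp},
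\[
P_\omega\big((z|X_N)_o>t\big)^2\le\bbQ\big((X_{-N}|X_N)_o>t-\delta\,\big|\,\omega\big)\qquad\text{for all }z,t.
\]
Taking $t$ to be a small multiple of $N$ and using $(z|X_N)_o\le KN$, we see that $\E_\Q[g_N]=vN+o(N)$. Fix $N$ with $\E_\Q[g_N]>0$. For each $m\ge0$, the process
\[
d(X_{-m},X_{jN})-\sum_{i<j}g_N(\omega_{iN}),\qquad j\ge0,
\]
is a submartingale with bounded increments. Azuma's inequality and Lemma \ref{lem:additive} yield $c_0>0$ such that for all $r$ and $k\ge1$,
\begin{align}\label{progress}
\sup_{m\ge0}\bbQ\big(d(X_{-m},X_k)-d(X_{-m},o)\le c_0k\big)\le C_rk^{-r}.
\end{align}
Let $n\ge k>\delta/c_0$. We apply \eqref{progress} once as stated and once to the path reversed at time $k$. Outside an event of probability $2C_rk^{-r}$, we get
\[
2(X_{-m}|X_k)_o<d(o,X_k)-c_0k,\qquad2(X_k|X_n)_o>d(o,X_k)+c_0k.
\]
By \eqref{hyp}, this implies $(X_{-m}|X_n)_o\le(X_{-m}|X_k)_o+\delta\le Kk+\delta$. For $n<k$ the last bound is trivial. Hence
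\begin{align}\label{devH}
\sup_{m,n\ge0}\bbQ\big((X_{-m}|X_n)_o>Kk+\delta\big)\le C_rk^{-r},
\end{align}
which proves the lemma in setting (B).

\subsubsection{The graph distance}

Now let the action be acylindrical. We follow the strategy of \cite{MS20}. The next lemma is a variant of their superlinear divergence estimate, and we include a proof.

\begin{lem}\label{lem:divergence}
For every $\lambda>0$ there is $D$ with the following property. Let $\gamma$ be a path in $G$ from $x$ to $y$, let $\gamma'$ be a path from $x'$ to $y'$, and let $\ell=d(x,y)\ge D$. If both paths have at most $\lambda\ell$ edges, $(x'|y)_x\le\ell/4$ and $(y'|y)_x\ge3\ell/4$, then $d_G(\gamma,\gamma')\le D$.
\end{lem}

\begin{proof}
The function $\pi(u)=(u|y)_x$ is $1$-Lipschitz for $d$. Let $M=K+\delta+1$ and $n=\lfloor\ell/(2M)\rfloor$. For $1\le i\le n$, let $u_i$ and $u_i'$ be the first vertices of $\gamma$ and $\gamma'$ with $\pi\ge\ell/4+iM$. The overshoot is at most $K$. Let $t_i$ be the total number of edges between $u_i$ and $u_{i+1}$ on $\gamma$ and between $u_i'$ and $u_{i+1}'$ on $\gamma'$. Then $\sum_it_i\le2\lambda\ell$.

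As $\pi(u_{i+1})>\pi(u_i)+\delta$, inequality \eqref{hyp} gives $(u_i|u_{i+1})_x\le\pi(u_i)+\delta$, and so $d(x,u_i)\le\pi(u_i)+\delta+d(u_i,u_{i+1})$. The same holds for $u_i'$. Since $(u_i|u_i')_x\ge\min\{\pi(u_i),\pi(u_i')\}-\delta$, we obtain
\[
d(u_i,u_i')\le Kt_i+K+4\delta.
\]
Choose $r=r(\lambda)$ such that $d(u_i,u_i')>r$ for at most $n/10$ indices $i<n$. Then choose $j$ with $jM-K\ge R(2r)$, and $t=t(\lambda)$ such that $t_i+\dots+t_{i+j-1}>t$ for at most $n/10$ indices. If $\ell$ is large, there is an $i$ for which the elements
\[
w=u_i^{-1}u_i',\qquad g=u_i^{-1}u_{i+j},\qquad g'=(u_i')^{-1}u_{i+j}'
\]
satisfy $d(o,w)\le r$, $d(g,wg')\le r$ and $d(o,g)\ge R(2r)$, and $g,g'$ have word length at most $t$. If $w$ and $w_0$ both satisfy these inequalities for given $g,g'$, then $ww_0^{-1}$ moves $\mathbf b$ and $g\mathbf b$ by at most $2r$. By acylindricity, $w$ lies in a finite set that depends only on $\lambda$. This bounds $d_G(u_i,u_i')$.
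\end{proof}

Let $\mathcal B_k$ be the event that, for both signs and all $j\ge k$ and $0\le i\le j$,
\[
d(o,X_{\pm j})\ge c_0j\qquad\text{and}\qquad(X_{\mp i}|X_{\pm j})_o\le c_0j/8.
\]
By \eqref{progress}, \eqref{devH} and a union bound, $\bbQ(\mathcal B_k^c)\le C_rk^{-r}$ for all $r$. Take $D$ from Lemma \ref{lem:divergence} with $\lambda=3/c_0$, and let $k$ be large. Fix a geodesic of $G$ from $X_{-m}$ to $X_n$. Let $i,j\ge0$ be minimal such that $X_{-i}$ and $X_j$ are within graph distance $D$ of points $x'$ and $y'$ on this geodesic.

Suppose that $\mathcal B_k$ occurs and $j\ge\max\{i,k\}$. Let $\gamma=(X_0,\dots,X_{j-1})$ and let $\gamma'$ be the part of the geodesic between $x'$ and $y'$, which has at most $2j+2D$ edges. With $\ell=d(o,X_{j-1})\ge c_0j-K$, we have
\[
(x'|X_{j-1})_o\le c_0j/8+K(D+1)\le\ell/4,\qquad(y'|X_{j-1})_o\ge\ell-K(D+1)\ge3\ell/4.
\]
Lemma \ref{lem:divergence} then contradicts the minimality of $j$. By symmetry, $i\ge\max\{j,k\}$ is impossible as well. So on $\mathcal B_k$ the geodesic passes within graph distance $k+D$ of $o$, and the defect for $d_G$ is at most $2(k+D)$. \hfill$\Box$

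\section{Proof of Theorem \ref{thm:CLT}}

Let $d$ be as in (A) or (B). We know from Lemma \ref{lem:speed} that $v>0$.

\subsection{Convergence under $\bbQ$}

By Lemma \ref{lem:deviation}, the sequence $a_n=\bbE[d(o,X_n)]$ satisfies $0\le a_m+a_n-a_{m+n}\le C$. Hence $|a_n-vn|\le C$. We use the dyadic decomposition of \cite{MS20}. Set
\[
H_l(m)=\sum_{j\ge0}d\big(X_{(j2^l)\wedge m},X_{((j+1)2^l)\wedge m}\big),\qquad\bar H_l(m)=H_l(m)-\bbE[H_l(m)].
\]
The difference $H_l(m)-H_{l+1}(m)$ is the sum of $Y\circ\theta^{j2^{l+1}}$ over $j<\lfloor m2^{-l-1}\rfloor$, where $Y=\Psi_{2^l,2^l}\circ\theta^{2^l}$, and of at most one further shifted defect from the incomplete block. By Lemmas \ref{lem:additive} and \ref{lem:deviation},
\[
\Big\|\max_{m\le n}|\bar H_l(m)-\bar H_{l+1}(m)|\Big\|_4\le C\sqrt{n2^{-l}}+Cn^{1/4}.
\]
For $2^l\ge m$ we have $H_l(m)=d(o,X_m)$. Summing over $k\le l\le\log_2n$ gives
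\begin{align}\label{approx}
\limsup_{n\to\infty}\frac1{\sqrt n}\Big\|\max_{m\le n}\big|\bar H_k(m)-(d(o,X_m)-vm)\big|\Big\|_4\le C2^{-k/2}.
\end{align}
For fixed $k$, Lemma \ref{lem:additive} shows that $(n^{-1/2}\bar H_k(\lfloor tn\rfloor))_t$ converges to $\sigma_kB$, with $\sigma_k=\lim_n n^{-1/2}\|\bar H_k(n)\|_2$. By \eqref{approx}, $\sigma_k$ converges to some $\sigma<\infty$, and $W^n$ converges in distribution to $\sigma B$ under $\bbQ$ \cite[Theorem 3.2]{Bil99}.

\subsection{Quenched convergence}

Following \cite{BS02}, we bound the variance of quenched expectations. Let $\tilde W^n$ be the linear interpolation of $W^n$, let $\Phi$ be a bounded Lipschitz function on $C[0,1]$, and set $\phi_n(\omega)=E_\omega[\Phi(\tilde W^n)]$. The triangle inequality gives $\|\tilde W^n\circ\theta^m-\tilde W^n\|_\infty\le Cm/\sqrt n$, so
\[
|\phi_n-\cP^m\phi_n|\le Cm/\sqrt n.
\]
With $m=\lceil n^{1/4}\rceil$, the variances $\var_\Q(\cP^m\phi_n)$ are summable in $n$ by Theorem \ref{thm:mixing}. Therefore $\phi_n-\E_\Q[\phi_n]\to0$ almost surely. Applying this to a countable convergence determining family of functions $\Phi$ proves the quenched convergence.

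\subsection{Positivity of the variance}

Let $\chi(\omega)=P_\omega(X_2=o)$, which is bounded away from $0$ and $1$ on $I$. We show that
\begin{align}\label{varbound}
\sigma^2\ge2v^2\,\E_\Q\Big[\frac{\chi}{1-\chi}\Big].
\end{align}
Let $\tau_\ell=\min\{j:d(o,X_{2j})\ge\ell\}$. Then $\tau_\ell/\ell\to1/(2v)$ almost surely and $d(o,X_{2\tau_\ell})=\ell+O(1)$. By the invariance principle, $(\tau_\ell-\ell/(2v))/\sqrt\ell$ converges under $\bbQ$ to a centered Gaussian law with variance $\sigma^2/(4v^3)$, possibly degenerate.

Let $\mathcal G$ be generated by $\omega$ and the sequence obtained from $(X_{2j})_{j\ge0}$ by erasing immediate repetitions. Given $\mathcal G$, the time $\tau_\ell$ is a sum of independent geometric holding times with uniformly bounded third moments. Its conditional variance is
\[
V_\ell=\sum_{j<\tau_\ell}\one_{\{X_{2j+2}\ne X_{2j}\}}\frac{\chi(\omega_{2j})}{(1-\chi(\omega_{2j}))^2}.
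\]
By the ergodic theorem, $V_\ell/\ell\to V_\infty:=\E_\Q[\chi/(1-\chi)]/(2v)$. Lyapunov's central limit theorem, applied conditionally on $\mathcal G$, gives
\[
\e^{-\sigma^2/(8v^3)}=\lim_{\ell\to\infty}\big|\bbE[\e^{\mathrm i\tau_\ell/\sqrt\ell}]\big|\le\lim_{\ell\to\infty}\bbE\big|\bbE[\e^{\mathrm i\tau_\ell/\sqrt\ell}\,|\,\mathcal G]\big|=\e^{-V_\infty/2}.
\]
This proves \eqref{varbound}, and so $\sigma^2>0$. \hfill$\Box$

\section{The variance for small $\varepsilon$}

Theorem \ref{thm:volatility} follows from \eqref{varbound} and the two lemmas below, whose constants do not depend on $\varepsilon\in(0,\kappa^{-1})$. We write $v(\varepsilon)$ and $\Q_\varepsilon$ for the speed in the graph distance and the reversible measure associated with $\mu_\varepsilon$.

\begin{lem}\label{lem:unifspeed}
If $\alpha<1-p_c$, then $v(\varepsilon)\ge c$.
\end{lem}

\begin{lem}\label{lem:traps}
If $0<\alpha<1$, then $\E_{\Q_\varepsilon}[\chi/(1-\chi)]\ge c/\varepsilon$.
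\end{lem}

\subsection{Proof of Lemma \ref{lem:unifspeed}}

As in \cite{BLS99,Vir00}, we observe the walk on an expanding subgraph. Construct $\omega$ and $O$ as in Section 3 with $p=1-\alpha$, and let the walk move in the environment $\omega^\varepsilon=\max(\omega,\varepsilon)$. Its successive visits to $O$ form a Markov chain, killed if there is no further visit. This chain is reversible for the weights $\pi(x)=\sum_y\omega^\varepsilon(x,y)$, which lie in $[\kappa^{-1},\Delta\kappa]$ on $O$. Its conductance across each $\eta$-open edge within $O$ is at least $\kappa^{-1}$. By \eqref{cheeger}, its nonnegative kernel has norm at most $1-c_1$ on $\ell^2(O,\pi)$, with $c_1>0$ independent of $\varepsilon$.

The probability that the $j$-th visit to $O$ takes place within distance $c_2j$ of $o$ is therefore at most $C(1-c_1)^j\Delta^{c_2j}$. This is summable for some $c_2>0$ independent of $\varepsilon$. So $v(\varepsilon)$ is almost surely at least $c_2$ times the frequency of visits to $O$. The fields $(\eta,\beta,\xi)$ seen from the walker are stationary under the law with density proportional to $\pi(o)$. Hence this frequency exists and has mean at least $p_O/(\Delta\kappa^2)$. \hfill$\Box$

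\subsection{Proof of Lemma \ref{lem:traps}}

Fix $s\in S$. Consider the event that the edge $\{o,s\}$ has conductance at least $\kappa^{-1}$, while all other edges at $o$ or $s$ have conductance $\varepsilon$. Its probability under $\Q_\varepsilon$ is at least $(1-\alpha)\alpha^{2\Delta-2}/(\Delta\kappa^2)$. On this event, $\chi\ge\Delta^{-2}$ and $1-\chi\le2\Delta\kappa\varepsilon$. \hfill$\Box$

\end{document}
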